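\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\F}{{\mathbb F}}
\newcommand{\fq}{{\mathbb F}_{q}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\dH}{\mathrm{d}_H}

\title{Construction and decoding of capacity-achieving linear codes over fields of constant size}
\author{Claude}
\date{Autonomous unpublished manuscript}

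\begin{document}
\maketitle

\begin{abstract}
The generalized Singleton bound of Shangguan and Tamo limits the fraction of errors that a code of rate $R$ can correct with lists of size $L$ to $\frac{L}{L+1}(1-R)$. Random linear codes come arbitrarily close to this bound over fields whose size does not depend on the length. The explicit codes known to do so over such alphabets are linear only over a proper subfield.
We construct, in every characteristic, explicit codes over a field of constant size which are linear over the whole field, come arbitrarily close to the bound, and can be list decoded up to that radius in deterministic polynomial time. They are subcodes of algebraic geometry codes whose evaluation places have pairwise coprime degrees.
The proof resembles a method of Castello, Polverino, Santonastaso and Zullo for Sidon spaces, in which a comparison of coefficients reduces a problem over a large field to one about multipliers in a small field.
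\end{abstract}

\noindent{\textbf{Keywords}: list decoding; generalized Singleton bound; algebraic geometry code; linear code; evasive subspace}\\

\noindent{\textbf{MSC2020}: Primary 94B27; 94B35. Secondary 11T71; 14G50.}

\section{Introduction}

List decoding, which goes back to Elias and Wozencraft, allows a decoder to return a short list of codewords instead of a single one; see \cite{KRZ} for a recent survey.
Let $F$ be a finite field and let $\dH$ be the Hamming distance on $F^n$. A code $\cC\subseteq F^n$ is \textbf{$(\tau,L)$-list decodable} if every ball of radius $\tau n$ contains at most $L$ codewords. Its \textbf{rate} is $\frac1n\log_{|F|}|\cC|$. We call $\cC$ \textbf{linear} only when it is an $F$-subspace of $F^n$, and \textbf{additive} when it is a subspace over some subfield of $F$.

The parameters of a list decodable code are constrained as follows.

\begin{theorem}\cite{ST}\label{thm:GSB}
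If $\cC\subseteq F^n$ is $(\tau,L)$-list decodable and $\tau n$ is an integer, then
\[ |\cC|\leq L\,|F|^{\,n-\lfloor (L+1)\tau n/L\rfloor}. \]
\end{theorem}

For long codes of rate $R$ this gives $\tau\leq \frac{L}{L+1}(1-R)+o(1)$, which is known as the \textbf{generalized Singleton bound}. As $L$ grows the bound tends to the \textbf{capacity} $1-R$. For $L>1$, a code within $\eps$ of the bound needs an alphabet of size exponential in $1/\eps$ \cite{AGL2}. So over a fixed alphabet the natural target is the radius $\frac{L}{L+1}(1-R-\eps)$.

The codes known to reach this radius, or at least the capacity, are mainly of three kinds.
\begin{enumerate}
\item \emph{Random linear codes.} After the work of Brakensiek, Gopi and Makam \cite{BGM} on generic Reed--Solomon codes, it was shown that random linear codes \cite{AGL1} and random puncturings of algebraic geometry codes \cite{BDGZ} reach the target over fields of size $2^{O(L/\eps)}$. These results give neither an explicit code nor an efficient decoder.
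\item \emph{Explicit additive codes.} Folded Reed--Solomon codes \cite{GR} reach the target over alphabets of polynomial size \cite{CZ}. Over constant alphabets, the subcodes of algebraic geometry codes in \cite{GX,GRZ} reach the capacity with larger lists, and the expander codes of Jeronimo, Mittal, Srivastava and Tulsiani \cite{JMST} reach the target. As is pointed out in \cite{JMST}, codes of this kind are linear only over a subfield.
\item \emph{Reed--Solomon codes with prescribed points.} Over prime fields they can be efficiently decoded up to the capacity with lists of polynomial size \cite{BCPZZ,Jer}, and in general the lists are not of constant size \cite{AGG}. Deterministic constructions beyond the Johnson bound are given in \cite{CGGGRZ}. All these codes are linear, but they need a field with at least $n$ elements.
\end{enumerate}

This leaves the problem of finding explicit linear codes over a fixed field which perform like the random ones in the first family. As far as we know, no such codes were available, even without a decoder. We solve the problem, with a decoder.

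\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $L$ be a positive integer and let $R,\eps$ be positive rational numbers with $R+\eps<1$. There is a finite field $F$ of characteristic $p$, with
\[ [F:\F_p]\leq (2L/\eps)^{O(L/\eps)}, \]
such that for infinitely many $n$ there is an $F$-linear code $\cC\subseteq F^n$ of dimension at least $Rn$ with the following properties.
\begin{itemize}
\item[i)] For $1\leq s\leq L$, for any distinct $c_0,\ldots,c_s\in\cC$ and any $y\in F^n$,
\[ \frac{1}{s+1}\sum_{l=0}^{s}\dH(c_l,y)>\frac{s}{s+1}(1-R-\eps)n. \]
In particular, $\cC$ is $\left(\frac{L}{L+1}(1-R-\eps),L\right)$-list decodable.
\item[ii)] A generator matrix of $\cC$ can be computed in deterministic polynomial time.
\item[iii)] Given $y\in F^n$, all the codewords within distance $\frac{L}{L+1}(1-R-\eps)n$ of $y$ can be found in deterministic polynomial time.
\end{itemize}
Both running times are at most $n^{O(L^2/\eps)}$, up to a factor which does not depend on $n$.
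\end{theorem}

Our method has a parallel in another subject. Castello, Polverino, Santonastaso and Zullo \cite{CPSZ} ask when the set $\{u+v\gamma \colon (u,v)\in U\}$ is a Sidon space, where $U$ is an $\fq$-subspace of $\F_{q^k}^2$ and $\gamma$ has degree at least three over $\F_{q^k}$. They compare the coefficients of the powers of $\gamma$, and they find that the answer depends only on the spaces of \textbf{multipliers}
\[ S_{(u,v)}=\{\lambda\in\F_{q^k}\colon \lambda(u,v)\in U\}, \]
which lie in the small field. It is then enough to choose $U$ with few multipliers \cite[Theorems 3.4 and 4.1]{CPSZ}.

We make a similar reduction for a function field $E$ and a constant field extension $EF$. Comparing coefficients bounds the agreements of a list of functions, up to the zeros of certain multipliers in $E$. These multipliers rarely vanish at places of large degree. However, coefficients can be compared only over a subfield that contains the coordinates of the evaluation places. To meet both needs we use places of several coprime degrees, and we choose the subfield after the list is given. For the decoder we then pass to a linear space of messages with few multipliers.

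Several ingredients are borrowed. Evaluation points of distinct prime degrees were used by Tamo, Ye and Barg \cite{TYB} to repair Reed--Solomon codes. The induction along a flag in Section \ref{sec:mult} follows Chen and Zhang \cite{CZ}. The interpolation step in Section \ref{sec:decoding}, and the idea of restricting the blocks of a local expansion, are due to Guruswami and Xing \cite{GX}. The module structure of these blocks was exploited by Guo and Ron-Zewi \cite{GRZ}.

Section \ref{sec:prel} recalls what we need on function fields. In Section \ref{sec:mult} we prove the bound on the agreements of a list, and in Section \ref{sec:constr} we construct curves to which it applies. Section \ref{sec:few} deals with the space of messages. The proof of Theorem \ref{thm:main} is completed in Section \ref{sec:decoding}.

\section{Function fields and constant field extensions}\label{sec:prel}

Let $E$ be a function field in one variable with full constant field $\fq$. For a divisor $D$ of $E$, let $\cL(D)$ be its Riemann--Roch space. If $F$ is a finite extension of $\fq$, then $EF=E\otimes_{\fq}F$ is a function field over $F$. The extension $EF/E$ is unramified, it preserves the degrees of divisors, and the Riemann--Roch space of $D$ in $EF$ is
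\[ \cL_F(D)=\cL(D)\otimes_{\fq}F. \]
Let $P$ be a place of $E$ whose degree divides $[F:\fq]$. Then every place $P'$ of $EF$ above $P$ is rational, and the functions of $E$ which are regular at $P$ take their values at $P'$ in $\F_{q^{\deg P}}$. These facts can be found in \cite[Section 3.6]{Sti}.

A nonzero $f\in\cL_F(D)$ has at most $\deg D$ zeros outside the support of $D$, counted with multiplicity. If $f,h\in\cL_F(D)$ are nonzero, then the divisor of $f/h$ is the difference of the effective divisors $(f)+D$ and $(h)+D$. Hence its zero divisor satisfies
\begin{equation}\label{eq:quotient}
\deg\,(f/h)_0\leq \deg D.
\end{equation}

We will also use the classical bound on the kernel of a linearized polynomial, in the following form.

\begin{lemma}\label{lem:ore}
Let $\sigma$ be an automorphism of a field $\mathcal K$ and let $G_0,\ldots,G_s\in\mathcal K$ be not all zero. Then the kernel of $\sum_{j=0}^s G_j\sigma^j$ has dimension at most $s$ over the fixed field of $\sigma$.
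\end{lemma}
\begin{proof}
We use induction on $s$, and we may assume $G_s\neq0$. The case $s=0$ is clear. Let $s\geq1$ and let $b\ne0$ be in the kernel. For every $h\in\mathcal K$,
\[ \sum_{j=0}^sG_j\sigma^j(bh)=\sum_{j=1}^sG_j\sigma^j(b)\,(\sigma^j(h)-h)=\sum_{i=0}^{s-1}G_i'\,\sigma^i(\sigma(h)-h), \]
where $G_i'=\sum_{j>i}G_j\sigma^j(b)$. Since $G'_{s-1}\neq0$ and the kernel of $h\mapsto\sigma(h)-h$ has dimension one, the assertion follows.
\end{proof}

\section{Multipliers and agreements of a list}\label{sec:mult}

Let $d_0\geq1$ and $d_1,\ldots,d_m\geq2$ be pairwise coprime integers, and put
\[ d=d_1\cdots d_m,\qquad \delta=\min\{d_1,\ldots,d_m\},\qquad F=\F_{q^{d_0d}}. \]
For $J\subseteq\{0,\ldots,m\}$, let $F_J$ be the subfield of $F$ of degree $\prod_{j\notin J}d_j$ over $\fq$. The integer $d_0$ is needed only for the decoder.

\begin{definition}
A \textbf{coprime system} of type $(d_1,\ldots,d_m)$ is a sequence of distinct places $P_1,\ldots,P_n$ of $E$ which contains exactly $n/m$ places of degree $d_j$, for each $j\in\{1,\ldots,m\}$.
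\end{definition}

\begin{notation}
Fix a coprime system and, for each $i$, one place $P_i'$ of $EF$ above $P_i$, with valuation $v_i$. Let $D$ be a divisor of $E$ of degree $u$, with $0\leq u<n$, whose support contains no $P_i$. The map
\[ \ev\colon f\in\cL_F(D)\mapsto (f(P_1'),\ldots,f(P_n'))\in F^n \]
is $F$-linear and injective. For $\cF\subseteq\cL_F(D)$ and $y\in F^n$, put
\[ \cF_i=\{f\in\cF\colon f(P_i')=y_i\}\quad\text{and}\quad \ex(\cF,y)=\sum_{i=1}^n(|\cF_i|-1)^+, \]
where $a^+=\max\{a,0\}$. We call $\ex(\cF,y)$ the \textbf{excess} of $\cF$ at $y$.
\end{notation}

To approach the generalized Singleton bound, the excess must be at most about $(|\cF|-1)u$. With rational places of $E$ this can fail, however large $F$ is.

\begin{example}\label{ex:rational}
Let $E=\fq(x)$, let $u$ divide $q-1$ and let $a,b,c$ be distinct $u$-th powers in $\fq^*$. Evaluate the polynomials
\[ 0,\qquad (c-b)(x^u-a),\qquad (c-a)(x^u-b) \]
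at the $3u$ points of $\fq$ where $x^u\in\{a,b,c\}$. At each of these points two of them agree, so the excess is $3u$ for a suitable $y$. Here the last two polynomials differ by a multiplier in $E$.
\end{example}

We first show that linear independence over $E$ persists over a subfield which contains almost all the degrees $d_j$.

\begin{lemma}\label{lem:subfield}
Let $f_1,\ldots,f_\rho\in EF$ be linearly independent over $E$, with $\rho\geq1$. Then they are linearly independent over $EF_J$ for some $J$ with $|J|\leq\rho-1$.
\end{lemma}
\begin{proof}
Let $r(J)$ be the dimension over $EF_J$ of the $EF_J$-span of $f_1,\ldots,f_\rho$. The function $r$ is nondecreasing, $r(\emptyset)=1$ and $r(\{0,\ldots,m\})=\rho$. So it is enough to prove that if $r(J)<\rho$, then $r(J\cup\{j\})>r(J)$ for some $j\notin J$.

Suppose that this fails for $J$. Choose $r(J)$ of the functions which are independent over $EF_J$, and let $f$ be one of the others. Then $f$ is a combination of the chosen functions, with unique coefficients in $EF_J$. For each $j\notin J$ the chosen functions are also independent over $EF_{J\cup\{j\}}$. As $r(J\cup\{j\})=r(J)$, they span $f$ over this smaller field. Hence the coefficients belong to
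\[ \bigcap_{j\notin J}EF_{J\cup\{j\}}=E\otimes_{\fq}\bigcap_{j\notin J}F_{J\cup\{j\}}=E, \]
because the degrees of the fields $F_{J\cup\{j\}}$, $j\notin J$, have greatest common divisor one. This contradicts the independence over $E$.
\end{proof}

Now let $\cF\subseteq\cL_F(D)$ be a finite set which contains $0$ and at least one other function. Choose a basis $f_1,\ldots,f_\rho\in\cF$ of its $E$-span. Let $Z_a=\langle f_1,\ldots,f_a\rangle_E$, with $Z_0=\{0\}$. The \textbf{classes}
\[ \cB_0=\{0\},\qquad \cB_a=\cF\cap(Z_a\setminus Z_{a-1})\quad(1\leq a\leq\rho) \]
are nonempty and form a partition of $\cF$. If $f\in\cB_a$ with $a\geq1$, then its \textbf{multiplier} is the unique $\lambda_f\in E^*$ such that
\[ f-\lambda_ff_a\in Z_{a-1}. \]
For a positive integer $L$, set
\begin{equation}\label{eq:kappa}
\kappa=u+\frac{Lu}{\delta}+\frac{Ln}{m}.
\end{equation}

\begin{proposition}\label{prop:classes}
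Suppose that $|\cF|\leq L+1$. Let $y\in F^n$ and let $b_i$ be the number of classes which meet $\cF_i$. Then
\[ \sum_{i=1}^n(b_i-1)^+\leq\rho\kappa. \]
\end{proposition}
\begin{proof}
Take $J$ as in Lemma \ref{lem:subfield} and let $\gamma$ generate $F$ over $F_J$. Every $h\in EF$ can be written uniquely as
\[ h=\sum_{0\leq e<[F:F_J]}h^{(e)}\gamma^e,\qquad h^{(e)}\in EF_J, \]
and $h^{(e)}\in\cL_{F_J}(D)$ whenever $h\in\cL_F(D)$. Since $f_1,\ldots,f_\rho$ are independent over $EF_J$, there are exponents $e_1,\ldots,e_\rho$ such that the form
\[ \Delta(h_1,\ldots,h_\rho)=\det\big(h_a^{(e_k)}\big)_{1\leq k,a\leq\rho} \]
satisfies $\Delta_0:=\Delta(f_1,\ldots,f_\rho)\neq0$. This form is $E$-multilinear and alternating, and it maps $\cL_F(D)^\rho$ into $\cL_F(\rho D)$. Therefore $v_i(\Delta_0)\geq0$ for all $i$, and
\begin{equation}\label{eq:zerosDelta}
\sum_{i=1}^nv_i(\Delta_0)\leq\rho u.
\end{equation}
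Moreover, if $h_a\in\cB_a$ for $1\leq a\leq\rho$, then
\begin{equation}\label{eq:triangular}
\Delta(h_1,\ldots,h_\rho)=\lambda_{h_1}\cdots\lambda_{h_\rho}\Delta_0.
\end{equation}

Let $f\in\cB_a$ with $a\geq1$. Apply \eqref{eq:triangular} with $h_a=f$ and $h_k=f_k$ for $k\neq a$. It shows that $\lambda_f$ is a quotient of two nonzero elements of $\cL_F(\rho D)$. By \eqref{eq:quotient}, its zero divisor has degree at most $\rho u$. Now $\lambda_f$ belongs to $E$, and the $P_i$ are distinct places of $E$ of degree at least $\delta$. So
\begin{equation}\label{eq:zerosmult}
\sum_{i=1}^nv_i(\lambda_f)^+\leq\frac{\rho u}{\delta}.
\end{equation}

We split the positions in two cases.

\noindent\textbf{Case 1}: $\deg P_i=d_j$ with $j\notin J$.\\
The functions in $\cL_{F_J}(D)$ take their values at $P_i'$ in $F_J$. Write $y_i=\sum_e y_i^{(e)}\gamma^e$ with $y_i^{(e)}\in F_J$. Comparing the coefficients of the powers of $\gamma$, we get
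\[ h^{(e)}(P_i')=y_i^{(e)}\quad\text{for all $e$ and all $h\in\cF_i$}. \]
Suppose that $b_i\geq2$. For $1\leq a\leq \rho$ choose $h_a\in\cB_a$, taking it in $\cF_i$ whenever possible. The matrix $(h_a^{(e_k)})$ is regular at $P_i'$. If $0\in\cF_i$, then $y_i=0$ and $b_i-1$ of its columns vanish at $P_i'$. If $0\notin\cF_i$, then $b_i$ columns have the same value at $P_i'$, and subtracting one of them from the others gives $b_i-1$ vanishing columns. In both cases $v_i(\Delta(h_1,\ldots,h_\rho))\geq b_i-1$. By \eqref{eq:triangular},
\[ (b_i-1)^+\leq v_i(\Delta_0)+\sum_{f\in\cF\setminus\{0\}}v_i(\lambda_f)^+, \]
and this is also true when $b_i\leq1$. By \eqref{eq:zerosDelta} and \eqref{eq:zerosmult}, these positions contribute at most $\rho u+L\rho u/\delta$.

\noindent\textbf{Case 2}: $\deg P_i=d_j$ with $j\in J$.\\
There are at most $(\rho-1)n/m\leq Ln/m$ such positions, and $b_i-1\leq\rho$ for each of them. So they contribute at most $\rho Ln/m$.

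Adding the two contributions gives $\rho\kappa$.
\end{proof}

The agreements inside each class can be handled by induction.

\begin{theorem}\label{thm:excess}
Let $\cF\subseteq\cL_F(D)$ with $|\cF|=s+1\leq L+1$, and let $y\in F^n$. Then $\ex(\cF,y)\leq s\kappa$. Consequently,
\[ \sum_{f\in\cF}\dH(\ev(f),y)\geq s(n-\kappa). \]
\end{theorem}
\begin{proof}
We use induction on $s$, the case $s=0$ being clear. Let $s\geq1$. After subtracting a fixed $f\in\cF$ from all the elements of $\cF$, and $\ev(f)$ from $y$, we may assume that $0\in\cF$. Form the classes $\cB_0,\ldots,\cB_\rho$. For every $i$,
\[ (|\cF_i|-1)^+=(b_i-1)^++\sum_{a=0}^\rho(|\cF_i\cap\cB_a|-1)^+. \]
There are at least two classes, so the induction hypothesis applies to each of them. Together with Proposition \ref{prop:classes}, it gives
\[ \ex(\cF,y)\leq\rho\kappa+\sum_{a=0}^\rho(|\cB_a|-1)\kappa=s\kappa. \]
Finally $\sum_i|\cF_i|\leq n+s\kappa$, and the sum of the distances is $(s+1)n-\sum_i|\cF_i|$.
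\end{proof}

\begin{remark}
Theorem \ref{thm:excess} holds for every coprime system, so no further genericity has to be checked. The genus of $E$ matters only for the dimension of the code.
\end{remark}

\section{Constructions of coprime systems}\label{sec:constr}

We need function fields over a fixed $\fq$ which have a coprime system much longer than their genus. Towers with many places of prescribed degrees have been studied before, see e.g.\ \cite{HST}. We give a direct construction, because we also have to compute in it. It starts from the following tower.

\begin{theorem}\cite{GS,Shum}\label{thm:GS}
Let $q=\ell^2$ and let $X=\fq(x_1,\ldots,x_h)$, where
\[ x_{i+1}^\ell+x_{i+1}=\frac{x_i^\ell}{x_i^{\ell-1}+1}\qquad(1\leq i<h). \]
Put $x=x_1$ and $\nu=\ell^{h-1}$. Then $[X:\fq(x)]=\nu$ and the genus of $X$ is at most $\ell\nu$. The pole of $x$ is totally ramified in $X$; denote by $\infty$ the place above it. If $a\in\fq$ and $a^\ell+a\neq0$, then the place $x=a$ splits completely in $X$. This gives $(\ell^2-\ell)\nu$ rational places, which we call \textbf{split places}.

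For fixed $q$ and any $k<(\ell^2-\ell)\nu$, the values of a basis of $\cL(k\infty)$ at all the split places can be computed in deterministic time polynomial in $\nu$.
\end{theorem}

Let $p$ be a prime and let $m\geq8$. Let $d_1,\ldots,d_m$ be distinct primes, all at least $m$ and different from $p$, and let $d$ be their product. Let $\ell$ be a power of $p$ such that
\begin{equation}\label{eq:ell}
\ell\equiv1\pmod d\qquad\text{and}\qquad\ell>2d.
\end{equation}
With $q=\ell^2$ and $X$ as above, define
\[ E=X(z),\qquad z^d=x. \]
The pole order $\nu$ of $x$ at $\infty$ is coprime with $d$. Hence $[E:X]=d$ and $\infty$ is totally ramified in $E$. The place $P_\infty$ above it is rational, so $\fq$ is the full constant field of $E$. For an integer $u\geq0$, put
\[ V_u=\bigoplus_{j=0}^{d-1}z^j\,\cL\left(\left\lfloor\frac{u-j\nu}{d}\right\rfloor\infty\right), \]
where the Riemann--Roch spaces on the right are those of $X$.

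\begin{proposition}\label{prop:curve}
Let $n=m\nu\lfloor q/2\rfloor$ and $g=d(\ell+1)\nu$. Then
\begin{itemize}
\item[i)] $E$ has a coprime system $P_1,\ldots,P_n$ of type $(d_1,\ldots,d_m)$, and a rational place $P_0\neq P_\infty$ with a local parameter $t=x-a_0$, where $a_0\in\fq$;
\item[ii)] $V_u\subseteq\cL(uP_\infty)$, $\dim V_u\geq u-g$ and $g\leq n/m$;
\item[iii)] for fixed $q$ and $F$, and for $u<n$, one can compute in deterministic polynomial time the values of a basis of $V_u$ at $P_1',\ldots,P_n'$, and the first $2n$ coefficients of its expansions in powers of $t$ at $P_0$.
\end{itemize}
\end{proposition}
\begin{proof}
i) Let $a\in\fq^*$ and let $k$ be the order of $a^{(q-1)/d}$. Every root $\beta$ of $T^d-a$ satisfies $\beta^q=a^{(q-1)/d}\beta$. So this separable polynomial has $d/k$ irreducible factors over $\fq$, all of degree $k$. Suppose that $a^\ell+a\neq0$. By Kummer's theorem, $E$ has $\nu d/k$ places above $x=a$, all of degree $k$ and unramified over $\fq(x)$.

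The map $a\mapsto a^{(q-1)/d}$ sends $\fq^*$ onto the $d$-th roots of unity, with fibres of size $(q-1)/d$. The number of $a\in\fq^*$ with $a^\ell+a=0$ is $\ell-1$, which is less than $(q-1)/d$. Thus some $a_0$ with $a_0^\ell+a_0\neq 0$ has $k=1$, and this gives $P_0$. Since $d_j$ is prime, at least $(d_j-2)(q-1)/d$ elements $a$ with $a^\ell+a\neq0$ have $k=d_j$. They give at least
\[ \left(1-\frac{2}{d_j}\right)(q-1)\nu\geq\frac34(q-1)\nu\geq\frac nm \]
places of degree $d_j$.

ii) The only pole of $z$ is $P_\infty$, of order $\nu$. A function in $\cL(k\infty)$ has pole order at most $dk$ at $P_\infty$. This proves the inclusion. By Riemann's inequality in $X$,
\[ \dim V_u\geq\sum_{j=0}^{d-1}\left(\frac{u-j\nu}{d}-\ell\nu\right)\geq u-g. \]
Finally, \eqref{eq:ell} gives $2d\leq\ell-1$, so $g\leq(q-1)\nu/2\leq n/m$.

iii) Since $d\geq2m$, we have $u/d<q\nu/4<(\ell^2-\ell)\nu$. Hence Theorem \ref{thm:GS} applies to all the summands of $V_u$. Each $P_i'$ is given by a split place $P$ and a root $\beta\in F$ of $T^d-x(P)$, and the value of $z^jf$ at $P_i'$ is $\beta^jf(P)$.

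The expansion of $z$ is obtained from $z^d=a_0+t$ by Hensel's lemma. It remains to expand the functions of $X$ at the split place $P$ below $P_0$. Let $\cA$ be the ring of functions of $X$ which are regular outside $\infty$. Choose in $\cA$ a function of least pole order in each residue class modulo $\nu$. These functions form a basis of $\cA$ over $\fq[x]$, and their pole orders are less than $(2\ell+1)\nu$. A function of $\cA$ with pole order less than $(\ell^2-\ell)\nu$ is determined by its values at the split places, and $2(2\ell+1)<\ell^2-\ell$. So linear algebra on these values gives the basis, its multiplication table, and the coordinates of the functions to be expanded.

We can therefore compute in $\cA/t^\mu\cA$, where $\mu$ is the least power of $p$ with $\mu\geq2n$. This ring is a product of $\nu$ copies of $\fq[t]/(t^\mu)$, one for each zero of $t$ in $X$. Find $\pi\in\cA$ with value $1$ at $P$ and value $0$ at the other zeros of $t$. Then $\pi^\mu$ is the idempotent of the factor at $P$. The expansion of $f\in\cA$ is the unique $\hat f\in\fq[t]/(t^\mu)$ with $\pi^\mu f=\pi^\mu\hat f$, which is found by solving a linear system.
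\end{proof}

Theorem \ref{thm:excess} now gives an explicit choice of evaluation places, in place of the random puncturing used in \cite{BDGZ}.

\begin{corollary}\label{cor:AG}
For $0\leq u<n$, the algebraic geometry code $\ev(\cL_F(uP_\infty))\subseteq F^n$ has dimension at least $u-n/m$. For $s\leq L$, the distances of any $s+1$ distinct codewords from any word add up to at least $s(n-u-2Ln/m)$.
\end{corollary}
\begin{proof}
Use Proposition \ref{prop:curve} ii), and note that $\delta\geq m$ and $u<n$ in \eqref{eq:kappa}.
\end{proof}

\section{Subspaces with few multipliers}\label{sec:few}

We keep the notation of Section \ref{sec:constr}. Let $F_0=\F_{q^d}$ and $Q=q^d$, so that $[F:F_0]=d_0$. For a subspace $M$ of $\cL_F(uP_\infty)$ and a nonzero $f\in M$, the analogue of the space $S_{(u,v)}$ of the Introduction is
\[ S_f=\{\lambda\in EF_0\colon\lambda f\in M\}. \]
It has the same size as the intersection of $M$ with the $EF_0$-span of $f$. For the decoder we need to bound the intersections of $M$ with all the $EF_0$-subspaces of small dimension. In \cite{GX,GRZ} this is achieved with a space $M$ which is linear over $F_0$. We show that $M$ can be taken linear over $F$. The conditions which define it are cyclic shifts of a single subspace.

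Let $c$ and $L$ be positive integers with $d_0\geq Lc$. Let $r$ be the least positive integer with $Q^{cr}\geq n$, and put $w=cr$. Thus
\[ n\leq Q^w\leq Q^cn. \]
Let $\mathcal R=F[t]/(t^w)$, which is a module over $F_0[t]/(t^w)$.

\begin{lemma}\label{lem:design}
For $N\leq n$, there are $F$-subspaces $H_0,\ldots,H_{N-1}$ of codimension $r$ in $\mathcal R$ such that
\[ \prod_{j=0}^{N-1}|W\cap H_j|\leq3\,Q^{wd_0L} \]
for every $F_0[t]/(t^w)$-submodule $W$ of $\mathcal R$ generated by $L-1$ elements. They can be computed in deterministic time $Q^{O(wd_0L)}$.
\end{lemma}
\begin{proof}
Let $\mathcal W$ be the set of these submodules. Then $|\mathcal W|\leq Q^{wd_0(L-1)}$, and each $W\in\mathcal W$ has at most $Q^{w(L-1)}$ elements. Identify $\mathcal R$, as an $F$-vector space only, with the extension field $\mathbb K$ of $F$ of degree $w$. Fix an $F$-subspace $H$ of codimension $r$, and consider its shifts $\alpha H$ with $\alpha\in\mathbb K^*$. A given nonzero vector lies in $\alpha H$ for a fraction
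\[ \frac{|H|-1}{|\mathbb K|-1}\leq Q^{-d_0r}\leq Q^{-wL} \]
of the values of $\alpha$. So, for each $W\in\mathcal W$, the average of $|W\cap\alpha H|$ over $\alpha$ is at most $1+Q^{-w}\leq1+1/n$.

Suppose that $H_0,\ldots,H_{k-1}$ have been chosen, and put
\[ \Phi_k=\sum_{W\in\mathcal W}\ \prod_{j<k}|W\cap H_j|. \]
By averaging, some shift $H_k=\alpha H$ gives $\Phi_{k+1}\leq(1+1/n)\Phi_k$. Such a shift is found by trying every $\alpha$. After $N$ steps we have $\Phi_N\leq3|\mathcal W|$, and this bounds each term of the sum. The model of $\mathbb K$, the set $\mathcal W$ and all the intersections can be computed by exhaustive search within the stated time.
\end{proof}

Fix $u<n$ and let $N=\lceil(u+1)/w\rceil$. The expansion at $P_0$ embeds $EF$ in $F((t))$ and $EF_0$ in $F_0((t))$. For $f=\sum_{i\geq0}a_it^i\in\cL_F(uP_\infty)$, define its $j$-th \textbf{block} as
\[ [f]_j=\sum_{i=0}^{w-1}a_{jw+i}\,t^i\in\mathcal R. \]
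With the subspaces of Lemma \ref{lem:design}, let
\begin{equation}\label{eq:M}
M=\{f\in V_u\otimes_{\fq}F\colon[f]_j\in H_j\ \text{ for }0\leq j<N\}.
\end{equation}

\begin{theorem}\label{thm:M}
The set $M$ is an $F$-subspace of dimension at least $u-g-n/c-r$. If $Z$ is an $EF_0$-subspace of $EF$ of dimension less than $L$, then
\[ |M\cap Z|\leq3\,(Q^cn)^{d_0L}. \]
\end{theorem}
\begin{proof}
The space $M$ is cut out by $Nr\leq n/c+r$ linear conditions over $F$, which proves the first assertion.

Let $\widehat Z$ be the $F_0((t))$-span of $Z$ in $F((t))$, and let $\Lambda=\widehat Z\cap F[[t]]$. This is a submodule of the free $F_0[[t]]$-module $F[[t]]$, which has finite rank. So $\Lambda$ is free of rank at most $L-1$, and its image $W$ in $\mathcal R$ is generated by $L-1$ elements.

Let $M_j$ be the set of functions in $M\cap Z$ which vanish at $P_0$ to order at least $jw$. Then $M_0=M\cap Z$, and $M_N=\{0\}$ because $Nw>u$. If $j<N$ and $f\in M_j$, then $t^{-jw}f\in\Lambda$, so $[f]_j\in W\cap H_j$. The additive map $f\mapsto[f]_j$ on $M_j$ has kernel $M_{j+1}$. Hence
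\[ |M\cap Z|\leq\prod_{j=0}^{N-1}|W\cap H_j|, \]
and we conclude by Lemma \ref{lem:design}.
\end{proof}

\section{Decoding of the codes}\label{sec:decoding}

We now fix the parameters. Given $p,L,R,\eps$ as in Theorem \ref{thm:main}, let
\[ c=\lceil8/\eps\rceil\qquad\text{and}\qquad m=Lc. \]
Let $d_1,\ldots,d_m$ be the first $m$ primes which are at least $m$ and different from $p$. Let $d_0$ be the power of two with $m\leq d_0<2m$; it is coprime with $d$. Let $\ell$ be the least power of $p$ which satisfies \eqref{eq:ell}. These choices determine $q$ and $F$.

For each level $h$ of the tower, Proposition \ref{prop:curve} gives a length $n$ and a number $g\leq\eps n/8$. We assume from now on that $h$ is large, and we put
\[ u=\lfloor(R+\eps/2)n\rfloor\qquad\text{and}\qquad\cC=\ev(M), \]
where $M$ is the space in \eqref{eq:M}. The first step of the next proof is the linear-algebraic interpolation of \cite{GX}.

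\begin{theorem}\label{thm:decoder}
Given $y\in F^n$, the codewords of $\cC$ within distance $\frac{L}{L+1}(1-R-\eps)n$ of $y$ can be found in deterministic time $n^{O(L^2/\eps)}$, up to a factor which does not depend on $n$.
\end{theorem}
\begin{proof}
Let $\sigma$ be the automorphism of $EF$ which fixes $E$ and acts on $F$ as $\alpha\mapsto\alpha^Q$. Its fixed field is $EF_0$, and it preserves $\cL_F(uP_\infty)$. Since $\deg P_i$ divides $d$, we have
\begin{equation}\label{eq:frob}
\sigma(f)(P_i')=f(P_i')^Q\qquad\text{for all }f\in\cL_F(uP_\infty).
\end{equation}
Let $k=\lfloor\frac{n-u}{L+1}\rfloor+g+1$. Since $g+1<\eps n/4$, we have
\begin{equation}\label{eq:agreement}
u+k\leq\frac{n+Lu}{L+1}+g+1<\frac{n+L(R+\eps)n}{L+1}<n.
\end{equation}
The third term in \eqref{eq:agreement} is a lower bound for the number of positions in which a codeword to be found agrees with $y$.

Compute $G_0\in V_{u+k}\otimes F$ and $G_1,\ldots,G_L\in V_k\otimes F$, not all zero, such that
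\[ G_0(P_i')+\sum_{j=1}^LG_j(P_i')\,y_i^{Q^{j-1}}=0\qquad(1\leq i\leq n). \]
They exist because the number of unknowns over $F$ is at least $u+(L+1)(k-g)>n$. The functions $G_1,\ldots,G_L$ are not all zero, since otherwise $G_0$ would have $n>u+k$ zeros and would be zero too. For $f\in M$, put
\[ \Theta(f)=G_0+\sum_{j=1}^LG_j\,\sigma^{j-1}(f)\in\cL_F((u+k)P_\infty). \]
By \eqref{eq:frob}, $\Theta(f)$ vanishes at $P_i'$ whenever $f(P_i')=y_i$. So \eqref{eq:agreement} gives $\Theta(f)=0$ for every $f$ that we have to find.

As $u+k<n$, the equation $\Theta(f)=0$ is equivalent to the vanishing of $\Theta(f)$ at $P_1',\ldots,P_n'$. By \eqref{eq:frob} this is an inhomogeneous linear system over $F_0$ in the coordinates of $f\in M$, and we solve it. Its set of solutions is either empty or a coset of $M\cap Z$, where
\[ Z=\Big\{f\in EF\colon\sum_{j=1}^LG_j\sigma^{j-1}(f)=0\Big\}. \]
By Lemma \ref{lem:ore}, $Z$ has dimension less than $L$ over $EF_0$. By Theorem \ref{thm:M}, there are at most $3(Q^cn)^{d_0L}$ solutions, and $d_0L=O(L^2/\eps)$. We enumerate them and keep those whose codeword is close enough to $y$.
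\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Chebyshev's estimate $d_j=O(m\log m)$, so $d\leq m^{O(m)}$. The number $p^{2\varphi(d)}$ satisfies \eqref{eq:ell}, so $\ell\leq p^{2d}$. Therefore
\[ [F:\F_p]\leq4d^2d_0\leq m^{O(m)}, \]
and $m\leq9L/\eps$. In particular $F$ does not depend on $n$.

By Theorem \ref{thm:M}, the code $\cC$ is $F$-linear, and for large $n$
\[ \dim\cC\geq(R+\eps/2)n-1-\frac{\eps n}8-\frac{\eps n}8-r\geq Rn, \]
because $r=O(\log n)$. Since $u+2Ln/m\leq(R+3\eps/4)n$, Property i) follows from Corollary \ref{cor:AG}. The definition of $M$ involves only the first $Nw\leq2n$ coefficients of the expansions at $P_0$. Hence Property ii) follows from Proposition \ref{prop:curve} iii) and Lemma \ref{lem:design}. Property iii) is Theorem \ref{thm:decoder}.
\end{proof}

Choosing $L$ in terms of the gap to the capacity, we obtain the following.

\begin{corollary}
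Let $R,\eta$ be positive rational numbers with $R+\eta<1$. In every characteristic there is a finite field carrying an explicit infinite family of linear codes of rate at least $R$ which can be list decoded in deterministic polynomial time from a fraction $1-R-\eta$ of errors, with lists of size at most $\lfloor(1-R)/\eta\rfloor$.
\end{corollary}
\begin{proof}
Let $L=\lfloor(1-R)/\eta\rfloor$ and $\eps=\eta-\frac{1-R}{L+1}>0$. Then $\frac{L}{L+1}(1-R-\eps)\geq1-R-\eta$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{remark}
By Theorem \ref{thm:GSB}, any infinite family with this rate and radius needs lists of size at least $(1-R)/\eta-1$. So the list size above is within one of the optimum.
\end{remark}

\section{Conclusions and open problems}

We have shown that explicit codes can be linear over a fixed field, come arbitrarily close to the generalized Singleton bound, and be decoded up to that radius in polynomial time. The list size is controlled by the multipliers of a list, once coefficients are compared over a suitable subfield. The running time is controlled by the multipliers of the space of messages.

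The following questions remain open.
\begin{itemize}
\item Our field has size doubly exponential in $(L/\eps)\log(2L/\eps)$, whereas size $2^{O(L/\eps)}$ is enough for random linear codes. The main loss comes from the product $d_1\cdots d_m$. Can explicit linear codes reach the smaller size?
\item Corollary \ref{cor:AG} applies to the whole algebraic geometry code, but our decoder applies only to the subcode $\cC$. It would be interesting to decode the whole code, and also to obtain a running time whose exponent does not depend on $L$ and $\eps$.
\item The construction needs a field with many subfields, so it says nothing about prime fields. Does Theorem \ref{thm:main} hold over a prime field of constant size?
\end{itemize}

\end{document}
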